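\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\FB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\FL}{\mathcal{L}}
\newcommand{\FN}{\mathcal{N}}
\newcommand{\FO}{\mathcal{O}}
\newcommand{\FX}{\mathcal{X}}
\newcommand{\FZ}{\mathcal{Z}}
\newcommand{\llb}{\mathopen{[\![}}
\newcommand{\rrb}{\mathclose{]\!]}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
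\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{assumption}[subsubsection]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{An orbifold inequality and the cohomology of minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the orbifold direct image of a relative minimal model with quotient singularities is a direct summand of the direct image of any smooth birational model, with the degrees prescribed by the ages. This extends the McKay correspondence to an inequality which holds, degree by degree, for all resolutions. It also shows that a smooth minimal model has the smallest Betti and Hodge numbers in its birational class, in every degree and every dimension.

The proof combines the quantum cohomology of root stacks of large order over a birational cobordism with the hard Lefschetz theorem.
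\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{}
Let $\Gamma$ be a finite subgroup of $\mathrm{SL}_n(\BC)$. The cohomological McKay correspondence, proved by Batyrev \cite{Ba99} and by Denef and Loeser \cite{DL02}, says that the Betti number $b_{2k}$ of a crepant resolution of $\BC^n/\Gamma$ is the number of conjugacy classes of age $k$. It comes from the orbifold formula in motivic integration. If $\FX$ is an orbifold without reflections and $X$ is its coarse space, this formula identifies the stringy class of $X$ with
\begin{equation}\label{orbformula}
\sum_F [F]\,\BL^{\age(F)},
\end{equation}
where $F$ runs over the components of the inertia stack of $\FX$, see \cite{Ya06}. Forey, Loeser and Wyss \cite{FLW} have recently extended it to smooth algebraic stacks.

Crepant resolutions are rare, and one may ask what \eqref{orbformula} says about the other smooth models $Y$ of $X$. The question is already of interest when $X$ is a smooth projective variety with $K_X$ nef. Wang proved in \cite{Wa98} that two birational varieties of this kind have the same Betti numbers, and that they minimize $H^2$ among all smooth projective models. He suggested that there should be a minimal cohomology theory in a birational class, realized exactly by the minimal models.

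Integration does not seem to reach such a statement. One has $K_Y\geq K_X$, hence an inequality between the two volumes, but this only controls the leading term of the difference of the Poincar\'e polynomials. The other coefficients of a motivic volume have no sign in general; stringy Hodge numbers themselves can be negative \cite{SU26}.

\subsection{}
Our main result is that \eqref{orbformula} is a lower bound in every degree. We call $\FX$ a \emph{canonical orbifold} if all its twisted sectors have age at least $1$. Its coarse space is then a variety with canonical quotient singularities, and every such variety arises in this way.

\begin{theorem}[\ref{main}]\label{intromain}
Let $W$ be a quasi-projective complex variety and let $\FX$ be a canonical orbifold whose coarse space $X$ is projective over $W$, with $K_X$ nef over $W$. Let $g\colon Y\to W$ be projective, with $Y$ smooth and birational to $X$ over $W$. Then
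\[
\bigoplus_F R(F\to W)_*\BQ\,[-2\lfloor \age F\rfloor]\quad\text{is a direct summand of}\quad Rg_*\BQ_Y .
\]
If $W$ is projective, then for every $k$ the Hodge structure $\bigoplus_F H^{k-2\lfloor\age F\rfloor}(F,\BQ)(-\lfloor\age F\rfloor)$ is a direct summand of $H^k(Y,\BQ)$.
\end{theorem}

When $W$ is a point and $\FX$ is a variety, this confirms Wang's expectation for smooth minimal models and rational coefficients.

\begin{corollary}[\ref{minimal}]
Let $X$ and $Y$ be birational smooth projective varieties with $K_X$ nef. Then $h^{p,q}(X)\leq h^{p,q}(Y)$ for all $p$ and $q$. All these inequalities are equalities if and only if $K_Y$ is nef.
\end{corollary}

At the other extreme, $W=X$ gives a McKay correspondence for arbitrary resolutions.

\begin{corollary}[\ref{mckay}]
For every projective resolution $Y\to\BC^n/\Gamma$ and every $k$, the Betti number $b_{2k}(Y)$ is at least the number of conjugacy classes of age $k$ in $\Gamma$.
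\end{corollary}

The embeddings we obtain are not canonical. We say nothing about integral coefficients, or about minimal models whose singularities are worse than quotient singularities.

Here is the strategy of the proof. We place $\FX$ and $Y$ at the two ends of a birational cobordism $\FB$, in the sense of W{\l}odarczyk \cite{Wl00}. Since $K_X$ is nef, $\FB$ can be chosen so that its log canonical class is nef, up to a combination of boundary divisors disjoint from $\FX$. We then take roots of a large order $r$ along the ends and along these divisors. On the root stack the intersection numbers of a curve with the boundary are determined modulo $r$ by the twisted sectors at its marked points. In the limit $r\to\infty$ this removes the curves which could lower degrees at the end $\FX$.

The two ends give classes $u$ and $v$ in the equivariant quantum cohomology of the root stack, and the generic orbit gives a relation $uv=q^\tau$. We construct a finitely generated module supported on the surface defined by this relation. Expanding at the end $\FX$ bounds its generic length from below by an orbifold Betti number. Specializing to the classical limit at the end $Y$ bounds the same length from above by the dimension of the cokernel of a Lefschetz operator, which is a Betti number of $Y$.

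Several of these ideas come from earlier work. The equivariant quantum cohomology of a master space is used to connect its quotients by Teleman \cite{Te14}, and by Iritani \cite{Ir23} in the proof of his blow-up formula. That formula underlies the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which compares the Hodge structures of birational varieties up to Tate twists. It does not retain the cohomological degree, which is our main concern, and we do not use it. McLean \cite{McL20} compares birational Calabi--Yau manifolds by Floer theory. Root stacks of large order are a known substitute for relative Gromov--Witten theory \cite{ACW17,TY20}, and we pass to the limit with ultraproducts as in \cite{dFM09}. Finally, the way a semicontinuity statement for a quotient ring yields an inequality in each degree is reminiscent of Stanley's monotonicity theorem for $h$-vectors \cite{St93}.

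The article is organized as follows. Section \ref{pre} collects what we need about correspondences and quantum multiplication. The cobordism is constructed in Section \ref{cob}, and its root stacks are studied in Section \ref{roots}. Section \ref{ineq} contains the proof of the main theorem and some examples, and Section \ref{apps} contains the applications.

\section{Preliminaries}\label{pre}

We work over $\BC$, and Chow groups and cohomology have rational coefficients. We fix a quasi-projective variety $W$ and let $T=\Gm$ act trivially on it.

\subsection{Orbifolds and divisors}
A \emph{smooth $W$-stack} is a smooth separated Deligne--Mumford stack $\FZ$ whose coarse space is projective over $W$. The connected components of the inertia stack $I\FZ$ are its \emph{sectors}; they are again smooth $W$-stacks. Inversion of automorphisms exchanges a sector $F$ with an isomorphic sector $F^{-1}$, and
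\begin{equation}\label{agedual}
\age F+\age F^{-1}=\codim F.
\end{equation}
A \emph{canonical orbifold} over $W$ is an irreducible smooth $W$-stack $\FX$ all of whose twisted sectors have age at least $1$. It has trivial stabilizers in codimension one, so $K_\FX$ is the pullback of $K_X$, and $X$ has canonical singularities by the Reid--Tai criterion.

We identify a $\BQ$-Cartier divisor with its pullbacks to higher birational models. In this way divisors on different models can be added and compared. We say that a divisor \emph{lives on} a model if it is equal to a $\BQ$-Cartier divisor on that model. Canonical divisors on different models are defined by the same rational form. We use the negativity lemma in the following form \cite[Lemma 3.39]{KM98}. If $h$ is a projective birational morphism of normal varieties, $-G$ is $h$-nef and $h_*G\geq0$, then $G\geq 0$ and $\Supp G$ is a union of fibers of $h$.

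\subsection{Correspondences and realizations}\label{real}
Let $\pi\colon\FZ\to W$ and $\pi'\colon \FZ'\to W$ be smooth $W$-stacks. A Chow class on $\FZ\times_W\FZ'$ induces a map on Chow groups, a morphism of Hodge structures up to twist if $W$ is projective, and a morphism from $R\pi_*\BQ$ to an even shift of $R\pi'_*\BQ$. These maps are compatible with composition, see \cite{CH00}. The coarse spaces are rational homology manifolds, so the formalism is the same as for smooth varieties, and the decomposition theorem \cite{BBD} applies to $R\pi_*\BQ$.

Fix an integer $k$. A \emph{realization} is one of the following graded vector spaces $\Phi(\FZ)=\bigoplus_{j\in\BZ}\Phi^{k+2j}(\FZ)$.
\begin{enumerate}
\item[(P)] For a simple perverse sheaf $\FF$ on $W$, put $\Phi^{k+2j}(\FZ)=\Hom(\FF,{}^p\mathcal H^{k+2j}(R\pi_*\BQ))$.
\item[(H)] For $W$ projective and a simple polarizable Hodge structure $V$ of weight $k$, put $\Phi^{k+2j}(\FZ)=\Hom(V(-j),H^{k+2j}(\FZ))$.
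\end{enumerate}
These spaces are finite dimensional and correspondences over $W$ act on them. When finite dimensionality is not needed, we also allow $\Phi$ to be the Chow group $A$, with codimension $j$ placed in degree $2j$.

If $T$ acts on $\FZ$ over $W$, we define $\Phi_T^d(\FZ)=\Phi^d(\FZ_l)$ for $l\gg d$, where $\FZ_l=[(\FZ\times(\BC^{l+1}\setminus 0))/T]$. This is a graded module over $A_T(\mathrm{pt})=\BQ[\lambda]$, on which equivariant correspondences act. It equals $\Phi(\FZ)[\lambda]$ if the action is trivial. For a realization, the Gysin sequence embeds $\Phi_T(\FZ)/\lambda$ in $\Phi(\FZ)$, so $\Phi_T(\FZ)$ is finitely generated over $\BQ[\lambda]$.

\subsection{Quantum multiplication}\label{quantum}
Let $\FZ$ be a smooth $W$-stack with a $T$-action and let $\omega$ be an ample line bundle on its coarse space. We only consider numerical classes $\beta$ of effective curves contracted in $W$. Finitely many of them have bounded degree $\omega\cdot\beta$. Let $\Lambda$ be the ring of formal sums $\sum_\beta c_\beta Q^\beta$ with $c_\beta\in\BQ$.

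For $\alpha\in A_T(I\FZ)$, the virtual class of the space of three-pointed twisted stable maps of genus zero and class $\beta$, with $\alpha$ inserted at the first point, defines a correspondence from $I\FZ$ to itself over $W$. Summing these with weights $Q^\beta$ gives the operator $\alpha*$. We use the following standard properties \cite[Sections 4--7]{AGV08}.
\begin{enumerate}
\item[(Q1)] The product $*$ makes $A_T(I\FZ)\widehat\otimes\Lambda$ a commutative $\Lambda[\lambda]$-algebra, and $\Phi_T(I\FZ)\widehat\otimes\Lambda$ a module over it. The term $\beta=0$ is the Chen--Ruan product \cite{CR04}, which we denote by a dot.
\item[(Q2)] The product is graded, if degrees on a sector $F$ are shifted by $2\age F$ and $Q^\beta$ has degree $-2K_\FZ\cdot\beta$.
\item[(Q3)] Every line bundle on $\FZ$ defines a second grading, with values in $\BQ/\BZ$. The degree of a sector is the age of the line bundle along it, and the degree of $Q^\beta$ is the degree of the line bundle on $\beta$.
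\end{enumerate}
Property (Q1) holds for every $\Phi$ because the splitting formula behind associativity is an identity of cycles on the space of stable maps. Properties (Q2) and (Q3) are the Riemann--Roch formula on twisted curves. In \cite{AGV08} the target is proper, but for curves contracted in $W$ the constructions only need properness over $W$, which makes the evaluation maps proper. The equivariant theory is the non-equivariant theory of $\FZ_l$ over $W\times\BP^l$.

\subsection{Limits of power series}\label{limits}
Fix a non-principal ultrafilter on the set of integers $r\geq2$, and let $\BK$ be the corresponding ultrapower of $\BQ$. It is a field. A sequence $(s_r)$ of power series over $\BQ$ in a fixed finite set of variables has a \emph{limit}, a power series over $\BK$, obtained by taking the class of the sequence of coefficients of each monomial.

Taking limits is a ring homomorphism. It commutes with the substitution of series, or of matrices of series, without constant term. Every power series over $\BK$ is a limit of polynomials. If each coefficient of $s_r$ vanishes for $r$ large, the limit is zero.

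\section{A cobordism with nef log canonical class}\label{cob}

From now on we work under the following

\begin{assumption}\label{ass}
\begin{enumerate}
\item $\FX$ is a canonical orbifold over $W$ of dimension $n$, with coarse space $X$, and $K_X$ is nef over $W$.
\item $Y$ is a smooth variety, $g\colon Y\to W$ is projective, and $Y$ is birational to $X$ over $W$.
\end{enumerate}
\end{assumption}

The goal of this section is the next statement.

\begin{proposition}\label{cobordism}
There are an irreducible smooth $W$-stack $\FB$ with a $T$-action, and an invariant simple normal crossing divisor $D=D_X+D_Y+\sum_{i\in I}D_i$, with the following properties.
\begin{enumerate}
\item $D_X\cong\FX$ and $D_Y\cong Y$. Each of them has an invariant open neighborhood which meets no other component of $D$ and is the total space of a line bundle, with $T$ acting with weight $\pm1$. For $D_X$ the line bundle is pulled back from $X$. For $D_Y$ it is $\FO(A)$, with $A$ ample.
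\item For some dense open subset $U$ common to $\FX$ and $Y$, the product $U\times\BP^1$ is an invariant open subset of $\FB$. It meets $D_X$ in $U\times 0$ and $D_Y$ in $U\times\infty$, and misses the other components.
\item There are $\nu_i\in\BQ$, for $i\in I\cup\{Y\}$, such that $K_\FB+D-\sum_i\nu_iD_i$ is nef over $W$.
\end{enumerate}
\end{proposition}

The point of (3) is that $D_X$ does not appear in the sum.

\subsection{The discrepancy divisor}
Let $G=K_Y-K_X$, on a common resolution. Then $-G$ is nef over $Y$, and the pushforward of $G$ to $Y$ is effective since $X$ is canonical. Hence $G\geq0$. The proof of the following lemma uses the argument of \cite{Ka08}.

\begin{lemma}\label{discrep}
The divisor $G$ lives on a normal variety $Z$ with a projective birational morphism $h\colon Z\to Y$ whose exceptional locus is contained in $\Supp G$.
\end{lemma}

\begin{proof}
Let $X_1\to X$ be a crepant $\BQ$-factorial terminal model \cite[Corollary 1.4.3]{BCHM}. Since $G\geq0$, the map $Y\dashrightarrow X_1$ extracts no divisor, and the divisors it contracts have positive coefficient in $G$. Choose an effective ample $\BQ$-divisor $H$ on $Y$, with pushforward $H_1$ on $X_1$. Take it so small that $(X_1,H_1)$ is klt and the pushforward of $G+H-H_1$ to $Y$ is effective.

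Let $eK_{X_1}$ be Cartier and $m>2ne$. Over $W$, the divisor $H_1$ is big and $K_{X_1}$ is nef, so $H_1+mK_{X_1}$ is $\BQ$-linearly equivalent to a big klt boundary. By \cite{BCHM}, a minimal model program for $(m+1)K_{X_1}+H_1$ over $W$ ends with a model on which this divisor is semiample. By the bound $2n$ on the length of extremal rays \cite{Ka91}, each step is trivial for the canonical divisor. So the latter does not change, and its $e$-th multiple stays Cartier and nef.

Let $X'$ be the ample model of $(m+2)K_{X_1}+H_1$ over $W$, and let $H'$ be the pushforward of $H$ to $X'$. The morphism from the last model to $X'$ only contracts curves of canonical degree zero, so $K_{X'}=K_X$. The program does not increase $H_1$, so $H'\leq H_1$, and $H\leq H'$ by the negativity lemma.

Let $Z$ be the normalized graph of $Y\dashrightarrow X'$, and consider
\[
G'=\bigl((m+2)K_Y+H\bigr)-\bigl((m+2)K_{X'}+H'\bigr)=(m+2)G+H-H'.
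\]
Then $-G'$ is $h$-ample and $h_*G'\geq0$. Hence $G'$ is effective and its support contains every curve contracted by $h$. As $G'\leq(m+2)G$, the lemma follows.
\end{proof}

\subsection{Gluing the two ends}
Let $s$ be a variable of weight one for $T$. Choose a very ample divisor $A$ on $Y$ such that $\bigoplus_{d\geq0}g_*\FO(dA)s^d$ is generated in degree one. Let $C$ be the relative spectrum of this algebra and $\overline C\supset C$ the projective cone over $W$. The complement $E_Y$ of the vertex in $\overline C$ is the total space of $\FO(A)$, whose zero section $D_Y$ is the divisor at infinity.

Choose a dense open $U_0\subset X$ over which $\FX\to X$ is an isomorphism, and which is also an open subset of $Y\setminus\Supp A$. Let $L$ be an effective ample Cartier divisor on $X$ whose support contains $X\setminus U_0$, and put $U=X\setminus\Supp L$. Replacing $L$ by a multiple, we may assume that the sections of $g_*\FO(A)$, viewed as rational functions on $X$, are sections of $\FO(L)$ vanishing on $\Supp L$. The total space
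\[
E_X=\Spec_X\bigoplus_{d\geq0}\FO(dL)s^d
\]
then maps to $C$. Its zero section $D_X$ and its fibers over $\Supp L$ go to the vertex. The rest is $U\times\Gm$, which maps isomorphically onto an open subset of $E_Y$. Let $B^\circ$ be obtained by gluing $E_X$ and $E_Y$ along $U\times\Gm$. It comes with a morphism $\psi\colon B^\circ\to\overline C$ which is an isomorphism over $E_Y$. We put
\[
\Theta=B^\circ\setminus E_X,\qquad \Theta'=B^\circ\setminus E_Y .
\]
These are disjoint closed subsets. Since $U$ is affine over $W$, the set $\Theta$ is a divisor.

\begin{lemma}\label{quasiproj}
The scheme $B^\circ$ is quasi-projective.
\end{lemma}

\begin{proof}
We show that $\FO(-aD_X+b\Theta)$ is $\psi$-ample for suitable $a$ and $b$. We may assume that $W$ is affine and work over $C$. On $E_X$ the divisor $-D_X$ is linearly equivalent to the pullback of $L$. So for some $a$, finitely many sections of $\FO(-aD_X)$ have affine non-vanishing loci covering $E_X$. For $b$ large they extend to sections of $\FO(-aD_X+b\Theta)$ vanishing on $\Theta$, with the same non-vanishing loci.

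Any other point has a neighborhood $\{\varphi\neq0\}\subset C$ on which the line bundle is trivial, with $\varphi$ a function vanishing on the vertex. A trivializing section multiplied by a high power of $\varphi$ extends to a section whose non-vanishing locus is this affine neighborhood. Hence the line bundle is ample, and in particular $B^\circ$ is separated.
\end{proof}

Let $\FB^\circ$ be the smooth stack obtained in the same way from $E_X\times_X\FX$ and $E_Y$. Its coarse space is $B^\circ$. We define its canonical divisor by the form $\eta\wedge ds/s$, where $\eta$ defines $K_X$ and $K_Y$. Omitting pullbacks, we then have
\begin{equation}\label{logcan}
K_{\FB^\circ}+D_X+D_Y=K_X\ \text{ over }E_X,\qquad K_{\FB^\circ}+D_X+D_Y=K_Y\ \text{ over }E_Y .
\end{equation}

\subsection{Proof of Proposition \ref{cobordism}}
We first embed $\FB^\circ$ equivariantly, as a dense open substack, in a smooth $W$-stack $\FB$ which maps to $\overline C$. This is the construction of \cite[Theorem 5.3]{Kr09}, carried out equivariantly. The frame bundle of $\FB^\circ$ is a variety with an action of $\mathrm{GL}_{n+1}\times T$, affine over $B^\circ$. By Lemma \ref{quasiproj} it embeds equivariantly in the $\mathrm{GL}_{n+1}$-stable locus of a projective variety. One then applies equivariant resolution and Kirwan's partial desingularization \cite{Ki85}, and resolves the closure of the graph of $\psi$. The preimage of $E_Y\subset\overline C$ in $\FB$ is $E_Y$ itself.

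We will modify $\FB$ by invariant blow-ups and functorial resolutions which do not change $\FB^\circ$; call these \emph{admissible}. Suppose an equivariant rational map to a projective $W$-scheme is regular on $O\cap\FB^\circ$, for some invariant open $O\subset\FB$. Then it becomes regular over $O$ after an admissible modification: blow up the closure of its base scheme in $O$.

After a first admissible modification, the closures of $\Theta$ and $\Theta'$ are disjoint. Let $O_X$ and $O_Y$ be their respective complements. They cover $\FB$, and they meet $\FB^\circ$ in $E_X\times_X\FX$ and in $E_Y$.

Let $\widehat C\to\overline C$ be the blow-up of the vertex. It is a $\BP^1$-bundle over $Y$, with an exceptional section $Y_0$ such that $D_Y-Y_0$ is linearly equivalent to $A$. For an integer $c$ put
\[
P_X=K_X,\qquad P_Y=K_Y+c(D_Y-Y_0),\qquad\text{so that}\qquad P_Y-P_X=G+cD_Y-cY_0 .
\]
The divisor $P_X$ is nef over $W$, and so is $P_Y$ for $c$ large. Over $E_Y$ we have $P_Y\geq P_X$. Over $O_X$ the divisor $D_Y$ is absent and the complement of the support of $Y_0$ is $U\times\Gm$, where $G$ vanishes. So for $c$ large we have $P_X\geq P_Y$ over $O_X$. Fix such a $c$.

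Let $P=\max(P_X,P_Y)$. That is, $\FO(lP)=\FO(lP_X)+\FO(lP_Y)$ for $l$ sufficiently divisible, on a model where this fractional ideal is invertible. It is a quotient of a sum of two nef line bundles, so $P$ is nef over $W$. We claim that $P$ lives on an admissible modification of $\FB$.

Over $O_X$ we have $P=P_X$, and it suffices to make the projection to $X$ regular there. Over $O_Y$ it suffices to show that $P$ lives on an equivariant projective modification of $\widehat C$ which is an isomorphism over $E_Y$.

Let $h\colon Z\to Y$ be as in Lemma \ref{discrep}. Since $Y$ is smooth, there is an ideal $\mathfrak j$ with zero set $h(\Supp G)$ whose normalized blow-up dominates $Z$. Since $\Supp G$ is a union of fibers of $h$, the divisor of $\mathfrak j$ is at most $bG$ for some integer $b$. The normalized blow-up of $\mathfrak j+\FO(-bcY_0)$ on $\widehat C$ is covered by two open sets. On the first one, which contains $E_Y$, this ideal is generated by $\FO(-bcY_0)$. There $G\geq cY_0$, and hence $P=P_Y$. On the second one $\mathfrak j$ is invertible, so $P_X$ lives there. It remains to blow up $\FO(lP_X)+\FO(lP_Y)$ on the second open set, which changes nothing on the overlap. This proves the claim.

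After a last admissible modification, $\FB\setminus\FB^\circ$ is a simple normal crossing divisor $\sum_{i\in I}D_i$. Properties (1) and (2) hold by construction. By \eqref{logcan}, the restriction of $P$ to $\FB^\circ$ is $K_{\FB^\circ}+D_X+D_Y+cD_Y$, which gives (3).\qed

\section{Quantum cohomology of root stacks}\label{roots}

Fix $(\FB,D)$ as in Proposition \ref{cobordism}. For $r\geq2$ let $\FB_r$ be the stack of $r$-th roots along all the components of $D$. It is a smooth $W$-stack with a $T$-action, with the same coarse space as $\FB$, and
\begin{equation}\label{rootK}
K_{\FB_r}=K_\FB+D-\tfrac1rD .
\end{equation}
We write $\overline M_r=\Phi_T(I\FB_r)$. The space $\Phi(I\FX)$ is graded with the shift by twice the age, and $|\gamma|$ denotes the degree of a homogeneous element.

\subsection{The classical product}
Locally $\FB=[V/\Gamma]$, and the components of $D$ are given by coordinates on which $\Gamma$ acts through characters. The root stack is obtained by adjoining $r$-th roots $\zeta_i$ of these coordinates and extending $\Gamma$ by a power of $\mu_r$. A sector of $\FB_r$ acts on $\zeta_i$ by $e^{2\pi\sqrt{-1}\,m_i/r}$, with $m_i\in[0,r)$ a rational number of bounded denominator. We call $m=(m_i)$ its \emph{contact vector}; here $i$ runs over $I\cup\{X,Y\}$. The sector has the same coarse space as a component of the preimage of $\bigcap_{m_i>0}D_i$ in $I\FB$, and it is determined by this component and by $m$.

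Let $x_i\in A_T(I\FB_r)$ be the fundamental class of the sector which lies over the untwisted copy of $D_i$ and whose contact vector is the basis vector $e_i$. We put $u=x_X$ and $v=x_Y$. The sectors with contact vector $e_X$ are gerbes over the sectors of $\FX$. Thus $\gamma\in\Phi(I\FX)$ defines an element $[\gamma]\in\overline M_r$, of degree $|\gamma|+2/r$. In the same way $y\in\Phi(Y)$ defines an element $[y]$ with contact vector $e_Y$.

\begin{lemma}\label{classical}
\begin{enumerate}
\item If $\Phi$ is a realization, $\overline M_r$ is generated over $\BQ[\lambda,u,v,(x_i)_{i\in I}]$ by a number of elements which does not depend on $r$.
\item The map $\Phi(I\FX)[u]\to\overline M_r$, $u^j\gamma\mapsto u^j\cdot[\gamma]$, is injective. Its image contains $u\cdot\overline M_r$, is stable under $\lambda$, and is killed by $v$ and by the $x_i$, $i\in I$. The same holds with the two ends exchanged.
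\item For $y\in\Phi(Y)$ we have $[Ay]\in\BQ\, v^r\cdot[y]+\lambda\overline M_r$.
\item For $y\in\Phi^d(Y)$ there is a class $\sigma(y)$ of degree $d$ on the untwisted sector such that $v\cdot\sigma(y)=[y]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the product with $x_i$ on a sector with $m_i+1\leq r$. The obstruction bundle has rank zero. So, up to a non-zero constant, the product is the restriction to $D_i$ if $m_i=0$, the identity of the underlying space if $0<m_i<r-1$, and the Gysin map from $D_i$ if $m_i=r-1$.

It follows that $\overline M_r$ is generated by the sectors with all $m_i\leq1$. Their sum does not depend on $r$ and is finitely generated over $\BQ[\lambda]$. This proves (1).

Since the normal bundle of $D_X$ comes from $X$, the coordinate $m_X$ is always an integer. Let $\overline M_X$ be the sum of the sectors with $m_X>0$ and of the image of the Gysin map from $D_X$. It contains $u\cdot\overline M_r$ and is killed by the classes supported away from $D_X$. On $\Phi(I\FX)[\lambda]$, the element $u^r$ acts as a non-zero multiple of the equivariant Chern class $\pm\lambda-L$ of the normal bundle. Hence the Gysin map is injective, $\overline M_X$ is a sum of $r$ copies of $\Phi(I\FX)[\lambda]=\Phi(I\FX)[u^r]$, and (2) follows. At the other end $v^r$ acts as a non-zero multiple of $A\mp\lambda$, which gives (3).

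For (4), apply to $y$ the equivariant correspondence given by the closure of the graph of $E_Y\to Y$. Over $E_Y$ the result is the pullback of $y$, so a non-zero multiple of it has the required property.
\end{proof}

\subsection{Expansion at the end $\FX$}
Powers of $u$ now refer to the quantum product.

\begin{lemma}\label{expansion}
After inverting $u$ and completing with respect to $Q$, every $a\in\overline M_r\widehat\otimes\Lambda$ has a unique expansion
\[
a=\sum_{\beta,j}Q^\beta\,u^j*[a_{\beta,j}],\qquad a_{\beta,j}\in\Phi(I\FX),
\]
with finitely many $j\in\BZ$ for each $\beta$. Only terms with $j\geq-1-\omega\cdot\beta$ occur.
\end{lemma}

\begin{proof}
Work over the Artinian quotient $\Lambda'$ of $\Lambda$ by the classes of degree larger than some bound, with maximal ideal $\mathfrak m$. Put $M=\overline M_r\otimes\Lambda'$. The localization $M[u^{-1}]$ is flat over $\Lambda'$. By Lemma \ref{classical}(2), the map $\Phi(I\FX)\otimes\Lambda'[u^{\pm1}]\to M[u^{-1}]$ is an isomorphism modulo $\mathfrak m$, hence an isomorphism. The same lemma gives
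\[
u*M\subset\Lambda'[u]*[\Phi(I\FX)]+\mathfrak mM,
\]
and iterating this inclusion gives the bound on $j$.
\end{proof}

Apply (Q3) to the $r$-th roots of the line bundles $\FO(D_i)$. This shows that the product is graded by contact vectors modulo $r$, where $Q^\beta$ has the vector $(D_i\cdot\beta)_i$. The next lemma is the key step.

\begin{lemma}\label{degree}
For every $(\beta,j)$ there is an $r_0$ such that the following holds for $r\geq r_0$. Let $a$ be homogeneous of contact vector $me_X$ and of degree $d+2m/r$, with $m\in\{0,1,2\}$. If $a_{\beta,j}\neq0$, then $|a_{\beta,j}|\geq d$.
\end{lemma}

\begin{proof}
By uniqueness, every term of the expansion has the same contact vector and the same degree as $a$. So
\[
D_i\cdot\beta\equiv0\quad(i\neq X),\qquad D_X\cdot\beta+j+1\equiv m\pmod{r\BZ}.
\]
For $r$ large these congruences are equalities, and in particular $D\cdot\beta+j+1=m$. By (Q2) and \eqref{rootK},
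\[
d+\frac{2m}r=|a_{\beta,j}|-2(K_\FB+D)\cdot\beta+\frac2r\,(D\cdot\beta+j+1).
\]
Thus $|a_{\beta,j}|=d+2(K_\FB+D)\cdot\beta$. Since $\beta$ is effective and $D_i\cdot\beta=0$ for $i\neq X$, Proposition \ref{cobordism}(3) gives $(K_\FB+D)\cdot\beta\geq0$.
\end{proof}

\subsection{The generic orbit}
In this subsection $\Phi$ is the Chow group. The degree zero part of $A(I\FX)$ is spanned by the unit, and $[1]=u$. The terms of the expansion of $\alpha\in A_T(I\FB_r)$ which involve $[1]$ therefore form a series in $Q$ and $u^{\pm1}$, which we call the \emph{scalar part} of $\alpha$. Let $\beta_0$ be the class of a fiber of $U\times\BP^1\to U$.

\begin{lemma}\label{scalar}
The scalar part of $x_i$ vanishes for $i\in I$. The scalar part of $v$ is $c_rQ^{\beta_0}u^{-1}$, with $c_r\in\BQ^\times$.
\end{lemma}

\begin{proof}
Since $X$ is canonical and $K_X$ is nef over $W$, no rational curve contracted in $W$ passes through a very general point of $U$. Let $\BP_r\subset\FB_r$ be the fiber over such a point. It is a projective line with two stacky points of order $r$. A rational curve in $\FB$ which is contracted in $W$ and meets this fiber projects to a point of $U$, so it is the fiber.

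Hence, for curves of bounded degree and after shrinking $U$, a stable map meeting $U\times\BP_r$ lies in a fiber. The space of such maps, with its obstruction theory, is the product of $U$ with the space of stable maps to $\BP_r$. So restriction to $\BP_r$ is a homomorphism for the quantum products. It kills $[\gamma]$ when $|\gamma|>0$. By Lemma \ref{expansion} for $\BP_r$, the scalar part of a class can therefore be computed on $\BP_r$.

The classes $x_i$, $i\in I$, restrict to zero. On $\BP_r$ we have $u\cdot v=0$, while $u*v$ and $Q^{\beta_0}$ both have degree $4/r$. So $u*v=c_rQ^{\beta_0}$. The constant $c_r$ counts the maps of degree one with the two given twisted markings and a third marking at a general point. The only such map is an isomorphism onto $\BP_r$, and it is unobstructed. Thus $c_r\neq0$.
\end{proof}

From now on we replace $v$ by $v/c_r$, and rescale $\sigma$ accordingly.

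\subsection{The limit of large order}
Let $\Phi$ be a realization. We specialize $Q^\beta$ to $q^{\omega\cdot\beta}$ and put $M_r=\overline M_r\llb q\rrb$ and $\tau=\omega\cdot\beta_0$. To absorb the poles in $u$ we substitute $q=zu^2$. By Lemma \ref{expansion}, the expansion becomes a map
\[
\rho_r\colon M_r\longrightarrow u^{-1}\Phi(I\FX)\llb z,u\rrb,\qquad \rho_r([\gamma])=\gamma .
\]
It transforms the operators $\lambda$, $v$ and $x_i$, $i\in I$, into commuting matrices, whose columns are $\rho_r(\lambda[\gamma])$, $\rho_r(v*[\gamma])$ and $\rho_r(x_i*[\gamma])$. We have $\rho_r(qM_r)\subset z\Phi(I\FX)\llb z,u\rrb$. So by Lemma \ref{classical}(2) these matrices have entries in $\BQ\llb z,u\rrb$, and the matrix of $v$ is divisible by $z$.

We now take limits as in Section \ref{limits}. Put
\[
S=\BK\llb q,u,v\rrb,\qquad S'=\BK\llb z,u\rrb,\qquad \FL=u^{-1}\Phi(I\FX)\otimes S' .
\]
We obtain commuting $S'$-linear operators $\lambda$, $v$, $x_i$ on $\FL$, and a map
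\[
\rho\colon\prod_rM_r\longrightarrow\FL
\]
which intertwines them with the quantum products. As $v$ is divisible by $z$, the ring $S$ acts on $\FL$. If $s\in S$ is the limit of a sequence $s_r\in\BQ[u,v]\llb q\rrb$, then $\rho((s_r*a_r)_r)=s\rho((a_r)_r)$. We filter $\FL$ by the submodules $\FL^{\geq d}$ spanned by the classes $\gamma$ with $|\gamma|\geq d$, and define $\FL^{>d}$ similarly.

\begin{proposition}\label{filtered}
\begin{enumerate}
\item If $y\in\Phi^d(Y)$, then $\rho(\sigma(y))\in\FL^{\geq d}$.
\item The operator $\lambda$ maps $\FL^{\geq d}$ to $\FL^{\geq d+2}$.
\item The operators $x_i$, $i\in I$, and $v-q^\tau/u$ map $\FL^{\geq d}$ to $\FL^{>d}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The coefficient of a given monomial in $z$ and $u$ involves only finitely many pairs $(\beta,j)$, from a set which does not depend on $r$. So Lemma \ref{degree} applies to all of them for $r$ large. Taking $a=\sigma(y)$ gives (1), and taking $a=\lambda[\gamma]$ gives (2).

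For (3), let $\alpha$ be $x_i$ or $v$, and expand it in the Chow ring. Then
\[
\alpha*[\gamma]=\sum_{\beta,j}Q^\beta\,u^j*[\alpha_{\beta,j}]*[\gamma].
\]
The degree zero components of the $\alpha_{\beta,j}$ contribute the scalar part, which is given by Lemma \ref{scalar}. For a component $\delta$ of positive degree, apply Lemma \ref{degree} to $[\delta]*[\gamma]$ with $m=2$. By the bound on $j$ in Lemma \ref{expansion}, a given monomial again involves only a fixed finite set of indices. So for $r$ large, $\delta$ only contributes classes of degree at least $|\delta|+|\gamma|$ to its coefficient.
\end{proof}

\section{The orbifold inequality}\label{ineq}

\subsection{The main result}
For a sector $F$ of $\FX$ we denote by $\pi_F\colon F\to W$ the structure map.

\begin{theorem}\label{main}
Suppose Assumption \ref{ass} holds. Put either $a_F=\lfloor\age F\rfloor$ for all sectors $F$, or $a_F=\lceil\age F\rceil$ for all sectors $F$.
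\begin{enumerate}
\item The complex $\bigoplus_FR\pi_{F*}\BQ[-2a_F]$ is a direct summand of $Rg_*\BQ_Y$.
\item If $W$ is projective, then for every $k$ the Hodge structure $\bigoplus_FH^{k-2a_F}(F)(-a_F)$ is a direct summand of $H^k(Y)$.
\end{enumerate}
\end{theorem}

We will deduce it from the following numerical statement.

\begin{proposition}\label{numerical}
Let $k\leq n$, let $\Phi$ be a realization as in Section \ref{real}, and let $\kappa$ be a real number with $k\leq\kappa<k+2$. Then the subspace of $\Phi(I\FX)$ spanned by the classes with $\kappa-2<|\gamma|\leq\kappa$ has dimension at most $\dim\Phi^k(Y)$.
\end{proposition}

\subsection{A module on the surface $uv=q^\tau$}
By Proposition \ref{filtered}, the quotient
\[
\overline\FL=\FL/(\FL^{>\kappa}+\lambda\FL)
\]
is a module over $S$ and over $S'$. Put $w=uv-q^\tau\in S$. By Proposition \ref{filtered}(3) there is an integer $c$ such that $w^c$ and the $x_i^c$, $i\in I$, act as zero on $\FL$. Let $\FN\subset\overline\FL$ be the image of $\rho$. It is an $S$-submodule.

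\begin{lemma}\label{fg}
The $S$-module $\FN$ is finitely generated.
\end{lemma}

\begin{proof}
By Lemma \ref{classical}(1), the quotient of $\overline M_r$ by $\lambda$ and the $x_i^c$ is generated over $\BQ[u,v]$ by elements $b_{1,r},\dots,b_{l,r}$, with $l$ independent of $r$. By successive approximation in $q$,
\[
M_r=\sum_{j=1}^l\BQ[u,v]\llb q\rrb*b_{j,r}+\lambda M_r+\sum_{i\in I}x_i^c*M_r .
\]
Applying $\rho$, we see that the images of the $l$ sequences $(b_{j,r})_r$ generate $\FN$.
\end{proof}

The ideal $(w)$ is prime and $w^c\FN=0$. So the localization $\FN_{(w)}$ has finite length, which we denote by $\ell$. We estimate it from each end.

\begin{lemma}\label{lower}
The dimension of the span of the classes with $\kappa-2<|\gamma|\leq\kappa$ is at most $\ell$.
\end{lemma}

\begin{proof}
Let $K'$ be the fraction field of $S'$ and $E=\overline\FL\otimes_{S'}K'$. It is the cokernel of $\lambda$ on the finite dimensional space $(\FL/\FL^{>\kappa})\otimes K'$, so it has the same dimension as the kernel. By Proposition \ref{filtered}(2), the kernel contains the classes with $\kappa-2<|\gamma|\leq\kappa$. It remains to show that $\dim E\leq\ell$.

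Since $\rho([\gamma])=\gamma$, the image of $\FN$ spans $E$. Hence the image of $w^j\FN/w^{j+1}\FN$ spans $w^jE/w^{j+1}E$. On the latter space $S$ acts through the homomorphism
\[
S/(w)\longrightarrow S',\qquad q\mapsto zu^2,\quad v\mapsto z^\tau u^{2\tau-1}.
\]
It is injective, since it sends the monomials $q^au^b$ and $q^av^{b+1}$, for $a,b\geq 0$, to distinct monomials. So the dimension of $w^jE/w^{j+1}E$ is at most the rank of $w^j\FN/w^{j+1}\FN$ over $S/(w)$. The sum of these ranks is $\ell$.
\end{proof}

\begin{lemma}\label{upper}
We have $\ell\leq\dim\Phi^k(Y)$.
\end{lemma}

\begin{proof}
Consider the prime ideal $\mathfrak q=(q,u)$ of $S$. The element $v$ is a unit in $S_\mathfrak q$, so $S_\mathfrak q/(w)$ is a discrete valuation ring with uniformizer $q$. The length of the cokernel of $q$ minus the length of its kernel is additive, and on a module over this valuation ring it is the rank. Therefore
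\[
\ell\leq\length(\FN_\mathfrak q/q\FN_\mathfrak q).
\]

The identities of Lemma \ref{classical} hold in $M_r$ modulo $qM_r$. Applying $\rho$, they give identities in $\FN/q\FN$. Denote by $\langle y\rangle$ the class of $\rho([y])$ in this quotient. By Lemma \ref{classical}(2), $v(\FN/q\FN)$ is contained in the submodule generated by the $\langle y\rangle$, and $u\langle y\rangle=0$. By Lemma \ref{classical}(3) we have $\langle Ay\rangle=0$, because $\lambda$ acts as zero on $\overline\FL$ and any sequence of scalar multiples of $v^r$ has limit zero. If $y$ has degree at least $k+2$, then $\langle y\rangle=0$ by Lemma \ref{classical}(4) and Proposition \ref{filtered}(1).

Thus $\FN_\mathfrak q/q\FN_\mathfrak q$ is a vector space over the residue field of $\mathfrak q$, of dimension at most
\[
\sum_{j\geq0}\dim\bigl(\Phi^{k-2j}(Y)/A\,\Phi^{k-2j-2}(Y)\bigr).
\]
Since $k\leq n$, multiplication by $A$ is injective in these degrees. This is the hard Lefschetz theorem in case (H) and its relative version \cite{BBD} in case (P). The sum therefore telescopes to $\dim\Phi^k(Y)$.
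\end{proof}

Lemmas \ref{lower} and \ref{upper} together prove Proposition \ref{numerical}.

\subsection{Proof of Theorem \ref{main}}
An element of $\Phi^{k-2a}(F)$, with $a\in\BZ$, has degree $k-2a+2\age F$ in $\Phi(I\FX)$. For $\kappa=k$ this degree lies in $(\kappa-2,\kappa]$ exactly when $a=\lceil\age F\rceil$. For $\kappa$ close enough to $k+2$ it does so exactly when $a=\lfloor\age F\rfloor$. So for either choice of the $a_F$, Proposition \ref{numerical} gives
\[
\sum_F\dim\Phi^{k-2a_F}(F)\leq\dim\Phi^k(Y)\qquad(k\leq n).
\]
In case (P) this says that, for $k\leq n$, every simple perverse sheaf occurs in the $k$-th perverse cohomology of $Rg_*\BQ_Y$ at least as often as in that of $\bigoplus_FR\pi_{F*}\BQ[-2a_F]$.

The complex $Rg_*\BQ_Y[n]$ is Verdier self-dual. By \eqref{agedual}, duality exchanges the two complexes $\bigoplus_FR\pi_{F*}\BQ[n-2a_F]$ given by the two choices of rounding. So the inequalities of multiplicities hold for $k\geq n$ as well. By the decomposition theorem all these complexes are sums of shifted simple perverse sheaves, and (1) follows.

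Part (2) follows in the same way from case (H), Poincar\'e duality and the semisimplicity of polarizable Hodge structures.\qed

\subsection{Examples}

\subsubsection{A terminal singularity}
Let $\FX=[\BC^4/\pm1]$ and $W=X$. There is no crepant resolution. The twisted sector is a point of age $2$, so every projective resolution has $b_4\geq1$. The blow-up of the origin has $b_0=b_2=b_4=b_6=1$. The bound is thus attained in degrees $0$ and $4$, and is strict in degrees $2$ and $6$.

\subsubsection{Symmetric powers}
Let $V$ be smooth and projective of dimension at least $2$. Then $[V^m/\mathfrak S_m]$ is a canonical orbifold, and its sectors bound from below the Hodge numbers of every projective resolution of $\mathrm{Sym}^mV$. If $K_V$ is nef, the bound holds for every smooth projective variety birational to $\mathrm{Sym}^mV$. For a surface it is attained by the Hilbert scheme of points.

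\section{Applications}\label{apps}

\subsection{Minimal models}
The orbifold formula determines the case of equality in Theorem \ref{main}.

\begin{proposition}\label{equality}
Suppose Assumption \ref{ass} holds and $W$ is projective. Then $\dim H^*(Y)\geq\sum_F\dim H^*(F)$, with equality if and only if $K_Y=K_X$ on a common resolution.
\end{proposition}

\begin{proof}
The inequality is Theorem \ref{main}(2). Write $p(\cdot)$ for the virtual Poincar\'e polynomial in a variable $t$. Take a common log resolution $Z$ with boundary components $E_j$, of log discrepancies $a_j$ for $X$ and $b_j\leq a_j$ for $Y$. For a vector $m$ of non-negative integers with support $J$, let $Z_m$ be the locus of points lying exactly on the $E_j$ with $j\in J$. The change of variables formula and the orbifold formula \cite{Ya06} give
\[
p(Y)-\sum_Fp(F)\,t^{2\age F}=\sum_mp(Z_m)\,(t^2-1)^{|J|}\,\bigl(t^{-2b\cdot m}-t^{-2a\cdot m}\bigr).
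\]
Each non-zero term on the right has a positive leading coefficient. So the sum vanishes if and only if $a=b$, that is $K_Y=K_X$.

If $K_Y=K_X$, the left side vanishes. By the Hodge--Deligne form of the same identity all ages are integers, and the total dimensions agree. Conversely, suppose they agree. Then the embeddings of Theorem \ref{main}(2) are isomorphisms for both choices of rounding. This forces all ages to be integers, and then the left side vanishes.
\end{proof}

\begin{corollary}\label{minimal}
Let $X$ and $Y$ be birational smooth projective varieties with $K_X$ nef. Then $H^k(X,\BQ)$ is a direct summand of the Hodge structure $H^k(Y,\BQ)$ for every $k$. The total Betti numbers are equal if and only if $K_Y$ is nef.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} and Proposition \ref{equality} with $W$ a point. If $K_Y=K_X$, then $K_Y$ is nef. If $K_Y$ is nef, then both $K_Y-K_X$ and $K_X-K_Y$ are effective.
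\end{proof}

So if a birational class contains a smooth minimal model, the smooth minimal models are exactly its smooth projective members of smallest total Betti number.

\subsection{Resolutions of singularities}

\begin{corollary}\label{mckay}
Let $\Gamma\subset\mathrm{SL}_n(\BC)$ be finite and let $g\colon Y\to\BC^n/\Gamma$ be a projective resolution. For every $k$, both $b_{2k}(Y)$ and $b_{2k}(g^{-1}(0))$ are at least the number of conjugacy classes of age $k$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main}(1) to $\FX=[\BC^n/\Gamma]$ and $W=X$, and take the hypercohomology or the stalk at the origin. The sectors correspond to the conjugacy classes, and each has a contractible coarse space with a single point over the origin.
\end{proof}

Taking $\FX$ to be a variety in Theorem \ref{main}(1) shows that a crepant resolution contains only the unavoidable summands of the decomposition theorem.

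\begin{corollary}
Let $f\colon X\to W$ be a projective resolution with $K_X$ nef over $W$, for instance a crepant resolution. Let $g\colon Y\to W$ be any projective resolution. Then $Rf_*\BQ_X$ is a direct summand of $Rg_*\BQ_Y$. In particular $b_k(f^{-1}(x))\leq b_k(g^{-1}(x))$ for every $x\in W$ and every $k$.
\end{corollary}

\begin{rmk}
Let $M$ be a projective Gorenstein variety whose stringy $E$-function is computed by the orbifold formula for algebraic stacks of \cite{FLW}. If $M$ has a crepant projective model with quotient singularities, Theorem \ref{main} shows that this formula bounds the Hodge numbers of all projective resolutions of $M$ from below. It would be interesting to know what replaces this bound when no such model exists.
\end{rmk}

\end{document}
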